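# Random Lévy Matrices at the Scale of the Level Spacing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the macroscopic eigenvalue density $\rho$ of Wigner-Lévy matrices remains valid down to the level spacing. For every stability index $0<\mu<2$ and any bounded range of energies, an interval $I$ contains $N\int_I\rho$ eigenvalues up to any given relative error, except with probability exponentially small in $N|I|$. This scale is optimal, and the result holds on both sides of the mobility edge and at the edge itself. We also prove that the mean density of an $N\times N$ matrix converges to $\rho$ at each nonzero energy, at a power rate and without any smoothing. Along the way we show that the real-axis integral equations for $\rho$ have exactly one solution, and that $\rho$ is positive, smooth, and analytic away from the origin.

## I. Introduction

Random matrices serve as models of disordered quantum systems and of noisy data, and the first thing asked of such a model is its eigenvalue density. For entries with light tails the answer is the semicircle law. It is accurate on very fine scales: it counts correctly the eigenvalues in any bulk interval that holds many of them [1].

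Much less is known when the entries have a power tail of index $\mu<2$. First, the diagonal elements of the resolvent stay random as $N\to\infty$. Second, the self-consistency equation is transcendental, and its stability has not been established at all real energies. Third, for $\mu<1$ the eigenvectors localize at large energy [2–4]. There the self-energy becomes real on the real axis, and the usual resolvent bounds, which rely on its imaginary part, fail.

In 1994, Cizeau and Bouchaud [2] derived integral equations for the density by a cavity argument at real energy. In 2006, Burda, Jurkiewicz, Nowak, Papp and Zahed [5] revised these equations and found close agreement with sampled spectra. They also observed numerically that the density equals a simple mean-field expression.

In 2008, Ben Arous and Guionnet [6] proved convergence on the macroscopic scale (see also [7,8]). They recovered the mean-field expression outside an exceptional set, provided the real-axis equations have a unique solution, which they left open. Belinschi, Dembo and Guionnet [7] showed that the density is analytic outside a finite set.

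In 2013, Bordenave and Guionnet [9] proved a local law for symmetric stable entries. It applies outside a finite set of energies, to intervals longer than a multiple of $N^{-\omega}(\log N)^2$. Here $\omega\le1/2$, and $\omega=\mu/(2+3\mu)\le1/5$ when $\mu\le1$. Later work reached finer scales in parts of the delocalized phase [10,11]. Aggarwal, Lopatto and Yau [11] proved GOE statistics at nonzero energies for $1<\mu<2$, and at small energies for all but countably many $\mu$. Their comparison method also gives access to scales near $1/N$ in those regions. For $\mu\le1$ away from small energies, and so throughout the localized phase, we know of no local law finer than that of [9].

Here we reach the scale $1/N$ for all $\mu$ and all energies. In section II we give the cavity argument an error bound that does not use the imaginary part of the self-energy, and we settle uniqueness (Result A). In section III we prove the local law (Result B). In section IV we remove the smoothing from the mean density altogether (Result C), as was done for Hermitian Wigner matrices in [12]. Section V concludes.

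## II. Wigner-Lévy Matrices

### Definition of the ensemble

Fix $0<\mu<2$, and put $a=\mu/2$ and $\gamma=1/\cos(\pi a/2)$. Let $H$ be a real symmetric $N\times N$ matrix with $H_{jk}=h_{jk}/N^{1/\mu}$. The $h_{jk}$, $j\le k$, are independent with a common $C^1$ density $p$. We assume that, for some positive constants $c,C,\theta$,

$$c(1+|x|)^{-1-\mu}\le p(x)\le C(1+|x|)^{-1-\mu},\qquad |xp'(x)|\le Cp(x),\tag{1a}$$

$$p(x)+p(-x)=\frac{\mu\gamma}{\Gamma(1-a)}\,x^{-1-\mu}+O(x^{-1-\mu-\theta})\qquad(x\to\infty),\tag{1b}$$

$$\Big|\int_{-U}^{U}xp(x)\,dx\Big|\le CU^{1-\mu}\qquad(U\ge1).\tag{1c}$$

The amplitude in (1b) only fixes the unit of energy, and corresponds to the choice $C'=1$ in [5]. Condition (1c) is automatic for $\mu<1$ and means zero mean for $\mu>1$.

As in [5], the Lévy densities are

$$L_\alpha^{\mathcal C,\beta}(x)=\frac1\pi\,\mathrm{Re}\int_0^\infty dt\,\exp\Big[itx-\mathcal C\,t^\alpha\Big(1+i\beta\tan\frac{\pi\alpha}2\Big)\Big].\tag{2}$$

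By their standard tail expansions [13], the laws $L_\mu^{\mathcal C,\beta}$ with $|\beta|<1$ (and $\beta=0$ if $\mu=1$) satisfy (1) after rescaling. So do the Student laws.

From (1) we have, for $U\ge N^{-1/\mu}$,

$$\mathbb P(|H_{12}|>U)\le\frac{CU^{-\mu}}N,\qquad\big|\mathbb E\,H_{12}^k\mathbf 1_{|H_{12}|\le U}\big|\le\frac{CU^{k-\mu}}N\quad(k=1,2).\tag{3}$$

We fix an energy window $|\lambda|\le\Lambda$ and an exponent $b$ with $a<b<\min(1,2a,a+\theta/2)$. Positive constants $c,C$ may change from line to line. They depend only on $p$, $\Lambda$ and a parameter $M$, which will itself be fixed in terms of $p$ and $\Lambda$. Complex powers take their principal values.

### Cavity recursion

For $0<\eta\le1$ put

$$s=\eta-i\lambda,\qquad R=(s+iH)^{-1}=i(\lambda+i\eta-H)^{-1}.$$

The matrix $R$ is complex symmetric, and $\mathrm{Re}\,R=\eta RR^*$ is positive definite. In particular

$$\sum_k|R_{jk}|^2=\frac{\mathrm{Re}\,R_{jj}}\eta.\tag{4}$$

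Let $A$ be the corresponding resolvent of $H$ with the first row and column removed, padded with zeros to size $N$. With $x=(0,H_{12},\dots,H_{1N})$, block inversion gives

$$\frac1{R_{11}}=s+iH_{11}+x^TAx,\qquad A_{jk}=R_{jk}-\frac{R_{j1}R_{1k}}{R_{11}}.\tag{5}$$

Equations (4) and (5) imply the deterministic bound

$$\sum_j|R_{jj}-A_{jj}|\le\frac1\eta.\tag{6}$$

Following [6,9], we work with the fractional moments $Y_q=\frac1N\sum_jR_{jj}^q$, $0<q\le1$. Each term lies in the convex cone $K_q=\{|\arg w|\le\pi q/2\}\cup\{0\}$, so

$$\cos\frac{\pi q}2\cdot\frac1N\sum_j|R_{jj}|^q\le\mathrm{Re}\,Y_q\le|Y_q|\le\frac1N\sum_j|R_{jj}|^q.\tag{7}$$

Their limits will be expressed through

$$\Phi_q(s,y)=\frac1{\Gamma(q)}\int_0^\infty dt\;t^{q-1}e^{-st-\gamma yt^a},\qquad\mathrm{Re}\,s\ge0,\quad\mathrm{Re}\,y>0.\tag{8}$$

These functions are holomorphic in $y$, and smooth in $(s,y)$ up to the boundary $\mathrm{Re}\,s=0$.

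### Generalized central limit theorem with an error bound

Let $\mathbb E_1$ be the average over the first row at fixed $A$. Call $A$ *regular* if

$$\frac1N\sum_j|A_{jj}|^a\ge\frac1M,\qquad\frac1N\sum_j|A_{jj}|^b\le M,\qquad\frac1{N^2}\sum_{j,k}|A_{jk}|^2\le\delta^2:=\frac M{N\eta}.\tag{9}$$

Put $y_A=\frac1N\sum_jA_{jj}^a$. We shall show that for regular $A$, and $N\eta$ larger than a constant,

$$\big|\mathbb E_1R_{11}^q-\Phi_q(s,y_A)\big|\le C(N\eta)^{-c},\qquad q=a,b,1.\tag{10}$$

By (5),

$$\mathbb E_1R_{11}^q=\frac1{\Gamma(q)}\int_0^\infty dt\;t^{q-1}e^{-st}\,\Omega(t),\qquad\Omega(t)=\mathbb E_1e^{-t(iH_{11}+x^TAx)}.\tag{11}$$

The factor $e^{-st}$ gives no damping until $t\sim1/\eta$. We therefore need both an approximation to $\Omega$ and a separate bound on its decay.

**i. Approximation.** By (1), the density of $h_{12}^2$ equals $a\gamma v^{-1-a}/\Gamma(1-a)+O(v^{-1-b})$ for all $v>0$. Integrating $1-e^{-wv}$ against it gives

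$$\mathbb Ee^{-wh_{12}^2}=1-\gamma w^a+O(|w|^b)=e^{-\gamma w^a}+O(|w|^b),\qquad\mathrm{Re}\,w\ge0.$$

The second step uses $a<b<2a$. Take $w=tA_{jj}N^{-1/a}$ and multiply over $j$. All factors have modulus at most one, so the errors add:

$$\big|\mathbb E_1e^{-t\sum_jA_{jj}x_j^2}-e^{-\gamma y_At^a}\big|\le Ct^bN^{1-b/a}.$$

Next consider the off-diagonal part $\mathcal O=\sum_{j\ne k}A_{jk}x_jx_k$. Replace by zero every $x_j$ with $|x_j|>U$, where $U\ge1$. By (3), this changes $x$ with probability at most $CU^{-\mu}$. The truncated entries have mean $O(U/N)$ and variance $O(U^2/N)$.

Split each truncated entry into its mean and a centred part. Then $\mathcal O$ splits into a constant, a linear and a quadratic term. By the last bound in (9), each has $L^2$ norm at most $CU^2\delta$. Choosing $U=\delta^{-1/4}$, we obtain

$$\mathbb E_1\min(2,t|\mathcal O|)\le CU^{-\mu}+CtU^2\delta\le C(1+t)\delta^{\mu/4}.$$

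Also $\mathbb E\min(2,t|H_{11}|)\le C(1+t)N^{-1/2}$ by (3). In the closed right half-plane $|e^{-w}-e^{-w'}|\le\min(2,|w-w'|)$. Hence

$$|\Omega(t)-e^{-\gamma y_At^a}|\le C(1+t)\Delta,\qquad\Delta=\delta^{\mu/4}+N^{1-b/a}+N^{-1/2}.\tag{12}$$

**ii. Decay.** Let $t\ge1$ and $\nu=\min(t^{a/2},N)$. By (1a) there is $c_1>0$ such that, for every $U\ge1$, $p$ dominates $c_1U^{-\mu}$ times the centred Gaussian density of variance $U^2$. Taking $U=(N/\nu)^{1/\mu}$, we may generate $x$ as follows. Each index is *marked* independently with probability $c_1\nu/N$. Given the marks the entries are independent, and the marked ones are centred Gaussians of variance $\nu^{-1/a}$.

We look for eight marked indices on which $A$ is well conditioned. Define $\kappa$ by $\kappa^a=1/(2M)$. By (9) and Hölder's inequality, at least $c_2N$ indices have $|A_{jj}|\ge\kappa$. Call $j\ne k$ neighbours if $|A_{jk}|>\kappa/16$. There are at most $256\delta^2N^2/\kappa^2$ ordered pairs of neighbours. For small $\delta$ there is therefore a set of at least $c_2N/2$ indices, each with $|A_{jj}|\ge\kappa$ and at most $c_2N/64$ neighbours.

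Generate the marks as the union of eight independent rounds, each marking an index with probability at least $c_1\nu/(8N)$. In each round pick a marked index of this set that neither equals nor neighbours an earlier pick. There are always at least $c_2N/4$ candidates, so the procedure fails with probability at most $8e^{-c\nu}$. On success it gives a set $J$ for which the $8\times8$ block $A_{JJ}$ has smallest singular value at least $\kappa-7\kappa/16\ge\kappa/2$.

Condition on the rounds and on the entries outside $J$, and write $x_J=\nu^{-1/\mu}g$ with $g$ standard Gaussian. The polynomial $Q(g)=\frac12g^Tg+t\,x^TAx$ has $\mathrm{Re}\,Q\ge0$ on $\mathbb R^8$. Its Hessian is $B=1+2t\nu^{-1/a}A_{JJ}$. If $g_*$ is its complex critical point, then

$$\mathbb E_g\,e^{-t\,x^TAx}=(\det B)^{-1/2}e^{-Q(g_*)},\qquad Q(g_*)=Q(\mathrm{Re}\,g_*)+\tfrac12(\mathrm{Im}\,g_*)^TB\,(\mathrm{Im}\,g_*).$$

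Thus $\mathrm{Re}\,Q(g_*)\ge0$. Since $\mathrm{Re}\,A_{JJ}\ge0$, every complex vector $v$ satisfies

$$\|Bv\|\ge2t\nu^{-1/a}\|A_{JJ}v\|\ge\kappa t^{1/2}\|v\|.$$

It follows that $|\det B|^{-1/2}\le\kappa^{-4}t^{-2}$. Adding the failure probability gives

$$|\Omega(t)|\le Ct^{-2}+Ce^{-cN},\qquad t\ge1.\tag{13}$$

Now split (8) and (11) at $t=\Delta^{-1/3}$. Use (12) below this point. Above it use (13) and $\mathrm{Re}\,y_A\ge1/(\gamma M)$. The two integrals differ by at most $C\Delta^{1/3}+Ce^{-cN}/\eta$. As $1/N\le\eta\le1$, this proves (10).

### Integral equations

The case $q=a$ of (10) leads to the equation

$$y=\Phi_a(s,y),\qquad y\in K_a\setminus\{0\},\tag{14}$$

which is known for $\mathrm{Re}\,s>0$ from [6,8]. We study it on the closed half-plane, treating $\Phi_a$ as a holomorphic self-map. This device is familiar from free probability [14].

Let $T$ be the positive stable variable with $\mathbb Ee^{-wT}=e^{-\gamma w^a}$. Then

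$$\Phi_a(s,y)=\mathbb E\,(s+y^{1/a}T)^{-a}.\tag{15}$$

For $\mathrm{Re}\,s>0$ this is Fubini's theorem. It extends to $\mathrm{Re}\,s=0$ by dominated convergence, since $T$ has a bounded density and $a<1$.

The quantity averaged in (15) lies in $K_a$, and in the interior of $K_a$ when $y$ does. Suppose instead that $y$ is on a boundary ray, so that $y^{1/a}$ is purely imaginary. For large $T$, the argument of the averaged quantity then has the sign opposite to $\arg y$. Since $T$ is unbounded, the average cannot lie on the ray containing $y$. So (14) has no solution on the boundary.

The interior of $K_a$ is conformally a disc, and $\Phi_a(s,\cdot)$ maps it into itself. This map is not the identity, since it tends to zero as $y\to+\infty$. By the Schwarz lemma it has at most one fixed point, and at a fixed point

$$\partial_y\Phi_a(s,y)\ne1.\tag{16}$$

For existence, note that (8) gives $|y|\le C/\mathrm{Re}\,y$ for any solution, hence $|y|\le C$. Then (15) gives $|y|\ge\gamma^{-1}\mathbb E(|s|+CT)^{-a}$. These bounds show that the set of $s$ admitting a solution is closed. By (16) and the implicit function theorem it is relatively open. It contains $s=0$, where $y=(\gamma\Gamma(1+a))^{-1/2}$. Hence there is exactly one solution $y(s)$ for every $\mathrm{Re}\,s\ge0$, and it is smooth in $s$.

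The ratio $(y-\Phi_a(s,y))/(y-y(s))$ extends continuously to $y=y(s)$. By uniqueness and (16) it never vanishes. Therefore

$$|y-y(s)|\le C\,|y-\Phi_a(s,y)|\tag{17}$$

for bounded $s$ and for $y$ in any compact subset of $K_a\setminus\{0\}$. No energy has to be excluded.

### Analytical properties of the density

On the real axis, $s=-i\lambda$, write $\gamma y=\mathcal C(1+i\beta\tan(\pi a/2))$. This identifies $K_a\setminus\{0\}$ with the set $\mathcal C>0$, $|\beta|\le1$. If $S$ has density $L_a^{\mathcal C,\beta}$, then $\mathbb Ee^{-itS}=e^{-\gamma yt^a}$ for $t>0$. As in (15), $\Phi_a(-i\lambda,y)=\mathbb E(-i(\lambda-S))^{-a}$. The real and imaginary parts of (14) become

$$\mathcal C=\int\frac{dx}{|x|^{a}}\,L_a^{\mathcal C,\beta}(\lambda-x),\qquad\beta\,\mathcal C=\int\frac{dx}{|x|^{a}}\,\mathrm{sign}(x)\,L_a^{\mathcal C,\beta}(\lambda-x).\tag{18}$$

These are the integral equations of [5]. We define

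$$\rho(\lambda)=\frac1\pi\mathrm{Re}\,\Phi_1\big(-i\lambda,y(-i\lambda)\big)=L_{\mu/2}^{\mathcal C(\lambda),\beta(\lambda)}(\lambda),\tag{19}$$

where the second equality is (2). This is the mean-field expression of [2,5]. Section III will show that it is the eigenvalue density.

Since $y(-i\lambda)$ is interior, $|\beta(\lambda)|<1$. Then $S$ is a difference of two independent positive stable variables, and its density is positive everywhere.

For $\lambda\ne0$, turn the contour in (8) by a small angle with the sign of $\lambda$. The factor $e^{-st}$ then decays exponentially, so $\Phi_q$ continues holomorphically to a full neighbourhood of $(-i\lambda,y(-i\lambda))$. By (16), $y(s)$ continues holomorphically as well. We have proved the following.

> **Result A.** For every $0<\mu<2$ and every real $\lambda$, equations (18) have exactly one solution with $\mathcal C>0$ and $|\beta|\le1$. The function (19) is strictly positive and infinitely differentiable on $\mathbb R$, and real analytic on $\mathbb R\setminus\{0\}$.

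## III. Local Law

### Concentration of the fractional moments

The usual martingale bound over the rows of $H$ requires $N\eta^2\gg1$. To reach $N\eta\gg1$ we use exchangeability of the rows instead, in the spirit of Chatterjee's version of Stein's method [15].

Collect the observables in a vector

$$Y=(Y_a,Y_b,\mathrm{Re}\,Y_1)\in\mathcal D=K_a\times K_b\times[0,\infty)\subset\mathbb R^5.$$

For $X=(X_1,X_2,X_3)\in\mathcal D$ with $X_1\ne0$, put

$$\Psi(X)=\big(\Phi_a(s,X_1),\,\Phi_b(s,X_1),\,\mathrm{Re}\,\Phi_1(s,X_1)\big).$$

Let $Y_*(s)$ be the value of $\Psi$ at $X_1=y(s)$. For $M\ge1$ let

$$\mathcal D_M=\{X\in\mathcal D:\ |X_1|\ge1/M,\ |X|\le M\}.$$

On $\mathcal D_{4M}$ the map $\Psi$ is bounded and Lipschitz, and (17) gives

$$|X-Y_*|\le C\,|X-\Psi(X)|.\tag{20}$$

Fractional powers are not Lipschitz at zero, so we shift them by a small $r>0$. Put

$$\xi(w)=\big((w+r)^a,(w+r)^b,\mathrm{Re}\,w\big),\qquad X=\frac1N\sum_j\xi(R_{jj}),\qquad X'=\frac1N\sum_j\xi(A_{jj}).$$

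For $\mathrm{Re}\,w\ge0$ we have $|(w+r)^q-w^q|\le r^q$, and $\xi$ has Lipschitz constant at most $3r^{a-1}$. With (6) this gives

$$|X-Y|\le2r^a,\qquad|X-X'|\le\epsilon:=\frac{3r^{a-1}}{N\eta}.\tag{21}$$

Below, $r$, $\epsilon$ and $1/(N\eta)$ are all smaller than a suitable constant.

Suppose $X'\in\mathcal D_{4M}$. By (4) and (7), applied to $A$, the matrix $A$ is regular with a larger constant in (9). Then (10) yields

$$|\mathbb E_1\xi(R_{11})-\Psi(X')|\le C\big(r^a+(N\eta)^{-c}\big),\qquad\mathbb E_1|\xi(R_{11})|\le C.\tag{22}$$

The second bound follows from the first, because each component of $\xi$ is bounded in modulus by a constant times its real part. We shall need no higher moment of $R_{11}$. This matters in the localized phase, where the second moment diverges as $\eta\to0$.

Let $\chi:\mathcal D\to[0,1]$ be a Lipschitz function equal to one on $\mathcal D_{2M}$ and to zero outside $\mathcal D_{3M}$. For a unit vector $n\in\mathbb R^5$ define

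$$Z(X)=\chi(X)\,n\cdot(X-\Psi(X)),\qquad\varphi(\tau)=\mathbb Ee^{\tau Z(X)}.$$

The function $Z$ is bounded and Lipschitz on $\mathcal D$. Permuting the indices changes neither $X$ nor the law of $H$, so

$$\varphi'(\tau)=\mathbb E\Big[e^{\tau Z(X)}\chi(X)\,n\cdot\big(\xi(R_{11})-\Psi(X)\big)\Big].$$

Let $0\le\tau\le1/\epsilon$. By (21), $e^{\tau Z(X)}$ and $e^{\tau Z(X')}$ differ by a bounded factor. Replacing $X$ by $X'$ inside the bracket changes it by at most

$$C(1+\tau)\,\epsilon\;e^{\tau Z(X')}\big(1+|\xi(R_{11})|\big)\,\mathbf 1_{X'\in\mathcal D_{4M}}.$$

The vector $X'$ does not depend on the first row. We can thus apply (22) both to this error and to the main term, and find

$$\varphi'(\tau)\le C_1\big(r^a+(N\eta)^{-c}+\epsilon+\tau\epsilon\big)\varphi(\tau),\qquad C_1\ge1.\tag{23}$$

Given $0<u\le1$, take $r^a$ to be a small constant times $u$. Then $\epsilon$ is a constant times $u^{1-1/a}/(N\eta)$. Assume, with $C$ large and $c$ small, that

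$$C(N\eta)^{-c}\le u\le1.\tag{24}$$

Then $C_1(r^a+(N\eta)^{-c}+\epsilon)\le u/2$, and (23) integrates to $\log\varphi(\tau)\le\tau u/2+C_1\epsilon\tau^2/2$. Markov's inequality at $\tau=u/(2C_1\epsilon)$ gives

$$\mathbb P(Z(X)>u)\le e^{-u^2/(8C_1\epsilon)}.$$

Apply this to the ten signed coordinate vectors $n$. If $Y\in\mathcal D_M$, then $\chi(X)=1$. Using (20) and (21), and rescaling $u$ by a constant, we obtain under (24)

$$\mathbb P\big(Y\in\mathcal D_M,\ |Y-Y_*|>u\big)\le10\exp\big(-cu^{1+2/\mu}N\eta\big).\tag{25}$$

### Descent to the level spacing

We remove the condition $Y\in\mathcal D_M$ by halving $\eta$ repeatedly, as is customary for Wigner matrices [16].

Start with $1/2<\eta\le1$, where $|R_{jj}|\le2$. Split $H$ into its entries of modulus larger than $U$ and the rest. Bound the rank of the first part by its number of nonzero entries, and use the Hilbert-Schmidt norm of the second. The number of eigenvalues outside $[-U,U]$ is then at most

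$$\Sigma=\sum_{j,k}\min(1,H_{jk}^2/U^2),\qquad\mathbb E\Sigma\le CNU^{-\mu}.\tag{26}$$

Since $\Sigma$ is a sum of independent terms in $[0,2]$, we have $\mathbb Ee^\Sigma\le e^{C\mathbb E\Sigma}$. For a large constant $U$ this gives $\mathbb P(\Sigma>N/2)\le e^{-N/4}$. Off this event $\mathrm{Re}\,Y_1\ge c$. Then also $|Y_a|\ge c$, by (7) and $|R_{jj}|\le2$. So $Y\in\mathcal D_M$ if $M$ is large.

By (4), $|\partial_\eta R_{jj}|\le\mathrm{Re}\,R_{jj}/\eta$. Halving $\eta$ therefore changes both $|R_{jj}|$ and $\mathrm{Re}\,R_{jj}$ by a factor between $1/2$ and $2$. Put

$$u_0=\min\Big(1,\ \tfrac12\inf_{|s|\le\Lambda+1}|y(s)|\Big)>0.$$

By (7), we can fix $M$ so large that $|Y-Y_*|\le u_0$ at height $2\eta$ implies $Y\in\mathcal D_M$ at height $\eta$.

Suppose $Y\notin\mathcal D_M$ at height $\eta$. Then either $\Sigma>N/2$, or the event in (25) occurs with $u=u_0$ at some height $2^k\eta\le1$, $k\ge1$. For $N\eta\ge C$ the total probability is at most

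$$e^{-N/4}+\sum_{k\ge1}10\,e^{-c2^kN\eta}\le Ce^{-cN\eta}.$$

Hence, for $|\lambda|\le\Lambda$, $\eta\le1$ and $u$ as in (24),

$$\mathbb P\big(|Y-Y_*|>u\big)\le C\exp\big(-cu^{1+2/\mu}N\eta\big).\tag{27}$$

### Counting eigenvalues

Let $P_\eta(x)=\eta/[\pi(x^2+\eta^2)]$. The function $\hat\rho_\eta(\lambda)=\mathrm{Re}\,Y_1/\pi$ is the empirical eigenvalue distribution convolved with $P_\eta$. Since $Y_*$ is smooth, $|Y-Y_*|\le u$ implies $\hat\rho_\eta(\lambda)=\rho(\lambda)+O(u+\eta)$.

Let $\mathcal N(I)$ be the number of eigenvalues in an interval $I$ of length $\ell\le1$ with endpoints $e_\pm$. Take $\eta=u^2\ell$. At distance $d$ from the nearer endpoint,

$$|\mathbf 1_I-\mathbf 1_I*P_\eta|\le\min(1,\eta\ell/d^2)\le2\pi u\ell\,P_{u\ell}(d).$$

Summing over the eigenvalues gives

$$\Big|\frac{\mathcal N(I)}N-\int_I\hat\rho_\eta\Big|\le2\pi u\ell\,\big(\hat\rho_{u\ell}(e_+)+\hat\rho_{u\ell}(e_-)\big).$$

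Because $|\partial_\lambda\hat\rho_\eta|\le\hat\rho_\eta/\eta$, it suffices to control $\hat\rho_\eta$ on a grid of mesh $u\eta$, which has $O(u^{-3})$ points. Apply (27) on this grid, and at the two endpoints with height $u\ell$. We get $|\mathcal N(I)/N-\int_I\rho|\le Cu\ell$, except with probability

$$Cu^{-3}\exp(-cu^{3+2/\mu}N\ell).$$

Condition (24) holds at these points if $u^DN\ell\ge C$, for a large enough constant $D\ge4+2/\mu$. The spare factor $1/u$ in the exponent then absorbs the prefactor $u^{-3}$. If $u^DN\ell<C$, the bound below is trivial. Rescaling $u$ gives our main result.

> **Result B.** Assume (1), and let $\Lambda>0$. There are constants $c,C,D>0$ such that for all $N$, all intervals $I\subset[-\Lambda,\Lambda]$ with $|I|\le1$, and all $0<u\le1$,
> $$\mathbb P\Big(\Big|\mathcal N(I)-N\int_I\rho(\lambda)\,d\lambda\Big|>uN|I|\Big)\le C\exp\big(-c\,u^DN|I|\big).\tag{28}$$

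Since $\rho>0$, the ratio $\mathcal N(I)/(N\int_I\rho)$ tends to one in probability whenever $N|I|\to\infty$, however slowly. No such law can hold for general intervals with bounded $N|I|$, because $\mathcal N(I)$ is an integer.

A union bound over a partition of $[-\Lambda,\Lambda]$ gives a simultaneous version. For fixed $u$, with probability tending to one, the relative error is at most $u$ for every subinterval longer than $C_u\log N/N$.

Finally, (28) for fixed $I$, together with (26), shows that $\int\rho=1$. So $\rho$ is the density of the limit law of [6], in our units.

## IV. Dilations and the Mean Density at a Fixed Energy

Below the level spacing only the ensemble average can converge. Write $\mathrm{tr}=\frac1N\mathrm{Tr}$, and define the mean density $\rho_N$ by $\mathbb E\,\mathrm{tr}f(H)=\int f\rho_N$. Integrating $\mathrm{Re}\,R_{11}$ over $H_{11}$ in (5) gives Wegner's bound [17]: for $f\ge0$,

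$$\mathbb E\big[\mathrm{tr}f(H)\,\big|\,(H_{jk})_{j<k}\big]\le N^{1/\mu}\|p\|_\infty\int f.\tag{29}$$

So $\rho_N$ exists, although this bound grows with $N$.

We must show that $\rho_N$ does not oscillate on short scales. We integrate by parts along a dilation of the entries, a method used for upper bounds on the density of states in [18]. The additional point here is that dilating only the large entries has almost the same effect on the spectrum as dilating all of them.

Let $\phi\in C_c^\infty(\mathbb R)$ with $\phi(0)=0$, and write $\phi[H]$ for the matrix with entries $\phi(H_{jk})$. Let $p_N$ be the density of $H_{12}$, and put

$$v(x)=x-\phi(x),\qquad\sigma=\frac{(vp_N)'}{p_N},\qquad\mathcal S=\sum_{j\le k}\sigma(H_{jk}).$$

By (1a), $\sigma$ is bounded and has mean zero. For $f\in C_c^\infty(\mathbb R)$, the divergence theorem for the vector field $(v(H_{jk}))_{j\le k}$ gives

$$\int xf'(x)\rho_N(x)\,dx=\mathbb E\,\mathrm{tr}\big(\phi[H]f'(H)\big)-\mathbb E\big[\mathcal S\,\mathrm{tr}f(H)\big].\tag{30}$$

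There is no boundary term. Indeed, the field grows at most linearly and $\mathrm{tr}f(H)$ is bounded, so the error from a smooth cutoff at a large radius tends to zero.

With $\phi=0$, (29) and (30) show that $x\rho_N(x)$ is Lipschitz at fixed $N$. We take the version of $\rho_N$ that is continuous away from zero.

Now set $U=N^{-1/(2\mu)}$. Let $\psi$ be a smooth even function equal to one on $[-1,1]$ and to zero outside $[-2,2]$. Let $\zeta\ge0$ be a nonzero smooth function supported in $[1,2]$. Choose

$$\phi(x)=x\,\psi(x/U)-k_N\,U\zeta(x/U),$$

with $k_N$ fixed by $\mathbb E\phi(H_{12})=0$. By (3), the first term has mean $O(U^{1-\mu}/N)$. By (1a), the mean of $U\zeta(H_{12}/U)$ is at least $cU^{1-\mu}/N$. Thus $|k_N|\le C$. This choice makes both terms on the right of (30) small.

**i.** The function $\sigma$ is bounded uniformly in $N$ and vanishes on $[-U,U]$. By (3),

$$\mathbb E\mathcal S^2\le CNU^{-\mu}=CN^{3/2}.\tag{31}$$

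**ii.** We use the matrix Bernstein inequality [19]. If $W_k$ are independent centred symmetric $N\times N$ matrices with $\|W_k\|\le B_0$ and $\|\sum_k\mathbb EW_k^2\|\le V$, then

$$\mathbb P\Big(\Big\|\sum_kW_k\Big\|\ge t\Big)\le2N\exp\Big(-\frac{t^2}{2V+2B_0t/3}\Big).$$

For the off-diagonal part of $\phi[H]$ we may take $B_0=CU$ and, by (3), $V=CU^{2-\mu}$. Choose $t=U^{(2-\mu)/4}$. The diagonal part has norm at most $CU$. Hence $\|\phi[H]\|\le CN^{-c}$ outside an event of probability $Ce^{-N^c}$ that depends only on the off-diagonal entries. On that event use $\|\phi[H]\|\le CN$ and (29). The outcome is

$$\big|\mathbb E\,\mathrm{tr}\big(\phi[H]f'(H)\big)\big|\le CN^{-c}\int|f'|\,(1+\rho_N).\tag{32}$$

Fix $0<|\lambda|\le\Lambda$, and let $I$ be the interval of length $\ell=N^{-7/8}$ centred at $\lambda$. Apply Result B in the window $\Lambda+1$, with $u=N^{-1/(16D)}$. Since $\mathcal N(I)\le N$, it gives

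$$\frac1\ell\int_I\rho_N=\rho(\lambda)+O(N^{-c}),\qquad\mathbb E\big(\mathcal N(I)/N\big)^2\le C\ell^2.\tag{33}$$

Take $f'=w_1-w_2$, where $w_1,w_2$ are smooth probability densities supported in $I$. Then $|f|\le\mathbf 1_I$. By (31), (33) and the Cauchy-Schwarz inequality, the last term of (30) is $O(N^{3/4}\ell)=O(N^{-1/8})$.

At fixed $N$, let $w_1$ tend to the point mass at $\lambda$, and let $w_2$ tend to $\mathbf 1_I/\ell$ in $L^1$. Equations (30), (32) and (33) give

$$|\lambda|\,|\rho_N(\lambda)-\rho(\lambda)|\le CN^{-c}\big(1+\rho_N(\lambda)\big).$$

For $|\lambda|\ge N^{-c/2}$ and large $N$, write $\rho_N\le\rho+|\rho_N-\rho|$ on the right and absorb the second term on the left. After renaming $c$ we obtain the following.

> **Result C.** Assume (1), and let $\Lambda>0$. There are constants $c,C>0$ such that, for all $N$,
> $$|\rho_N(\lambda)-\rho(\lambda)|\le CN^{-c}\qquad\text{whenever }N^{-c}\le|\lambda|\le\Lambda.\tag{34}$$
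> In particular $\rho_N(\lambda)\to\rho(\lambda)$ at every $\lambda\ne0$, and $\int|\rho_N-\rho|\to0$ by Scheffé's lemma.

## V. Conclusions

The integral equations of [5] determine a single function, given by the mean-field formula (19). It describes the spectrum of one large matrix on every scale above the level spacing, and the averaged spectrum at every nonzero energy. Compared with [9], the scale $N^{-\omega}(\log N)^2$ is replaced by $1/N$, the exceptional energies disappear, and the entries need be neither symmetric nor exactly stable.

We close with two remarks.

**i.** The proof never distinguishes localized from extended states. The decay (13) comes from the large entries of a single row, whether the self-energy is real or complex. Equation (28) therefore holds uniformly across a mobility edge, and by Result A the density has no singularity there.

**ii.** Some questions remain open. We have not optimized the exponents $c$ and $D$. Result C does not cover $\lambda=0$, which a dilation leaves fixed, although Result B does. Condition (1a) excludes totally skewed entries, $\beta=\pm1$. Finally, we do not prove the Poisson statistics predicted beyond the mobility edge [3], but (34) fixes the mean number of eigenvalues in a microscopic window there.
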